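\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\lov}{{\rm lov}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\val}{{\rm val}}
\newcommand{\ddc}{dd^c}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Wc}{\mathscr{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}

\title{Topological entropy of a meromorphic correspondence with a strictly dominant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if one dynamical degree of a meromorphic correspondence on a compact K\"ahler manifold exceeds all the others, then the topological entropy equals the logarithm of this degree. For maps, this is the entropy formula conjectured by Guedj. For such maps over a number field, we also obtain a measure of maximal entropy. Without a strictly dominant degree, the formula can fail on every birational model, contrary to a conjecture of Friedland.
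\end{abstract}

\noindent{\bf AMS classification:} 37B40, 37F80, 37F05, 32U40

\noindent{\bf Key-words:} correspondence, entropy, dynamical degree, quasi-psh function

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $k$, and $\omega$ is a K\"ahler form with $\int\omega^k=1$. A meromorphic correspondence $f$ on $X$ has a topological entropy $h(f)$ and dynamical degrees $d_0,\ldots,d_k$, see Section \ref{s:words}. Dinh and Sibony \cite{DS} proved that
\begin{equation}\label{DS}
h(f)\leq\lov(f)=\max_{0\leq q\leq k}\log d_q,
\end{equation}
where $\lov(f)$ is the growth rate of the volume of the graph of $(f,\ldots,f^n)$. For holomorphic maps, equality holds by the theorems of Gromov and Yomdin \cite{Gromov,Yomdin}. It fails for the map $(z^2,w+1)$ on $\P^2$, see \cite{Guedj}, and for the correspondence $w^2=z^2+1$ on $\P^1$, see \cite{DS}. In both examples, two degrees share the maximal value. We show that this is the only way in which equality can fail. Call $d_p$ {\it strictly dominant} if $d_p>d_q$ for every $q\neq p$.

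\begin{theorem}\label{main}
If a meromorphic correspondence $f$ on a compact K\"ahler manifold has a strictly dominant dynamical degree $d_p$, then
$$h(f)=\lov(f)=\log d_p.$$
\end{theorem}

For maps, this formula is part of a conjecture of Guedj \cite[Conjecture 3.2]{Guedj}. It was known for $p=k$, see \cite{Guedj2,DNT}. For $p<k$ and non-holomorphic maps, it was obtained under additional hypotheses: energy conditions on surfaces \cite{Dujardin,DDG}, conditions on the indeterminacy set \cite{dTV,Vigny}, or a toric structure \cite{DR}. To our knowledge, it was open even for birational maps of $\P^2$. For correspondences on $\P^1$, see \cite{BS}.

Guedj's conjecture also predicts a measure of maximal entropy. An invariant probability measure of a meromorphic map is {\it adapted} if it integrates the logarithm of the distance to the indeterminacy and critical sets.

\begin{theorem}\label{measures}
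Let $f$ be a dominant meromorphic self-map of $X$ whose degree $d_p$ is strictly dominant.
\begin{enumerate}
\item[i)] The supremum of the entropies of adapted ergodic measures is $\log d_p$.
\item[ii)] If $X$ is projective and $X$, $f$ are defined over a number field, this supremum is attained.
\end{enumerate}
\end{theorem}

By de Th\'elin's theorem \cite{dT}, a measure as in {\it ii)} is hyperbolic. For birational maps of surfaces, {\it ii)} follows from the work of Jonsson and Reschke \cite{JR} and from \cite{Dujardin}. Luo and Zhou \cite{LZ} recently proved that an adapted measure of entropy $\log d_p$, if it exists, is unique and describes the distribution of periodic points, provided that these satisfy a sharp counting bound. We do not settle the whole of Guedj's conjecture. In particular, the existence of a measure of maximal entropy for arbitrary complex coefficients remains open.

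Friedland \cite[Conjecture 5.1]{Friedland} conjectured that every dominant rational map has a smooth birational model on which \eqref{DS} is an equality. The following result shows that the hypothesis of Theorem \ref{main} cannot be removed even in this weaker form.

\begin{theorem}\label{example}
The map $f(t,z)=\big(t+1,\,z^2+t^{-1}z^{-2}\big)$ has $d_2=4$, but its entropy is at most $\log2$ on every smooth projective model.
\end{theorem}

The proof of Theorem \ref{main} concerns {\it tame} orbits, whose logarithmic distance to the singularities is bounded on average. In Section \ref{s:entropy} we show, for any correspondence, that the entropy is at least the growth rate of the volume of tame orbits. This is a Yomdin type inequality. De Th\'elin and Vigny \cite{dTV} proved one for maps, under a stronger hypothesis of convergence of the averages. In Section \ref{s:growth} we show that tame orbits carry almost all the volume growth. There we use the bigness of classes such as $(f^{2N})^*\omega+\omega-4(f^N)^*\omega$, an idea taken from the recursive inequalities of Xie \cite{Xie} and Matsuzawa--Wang \cite{MW}. The potentials of these classes add up to a weight which penalizes the singularities and is plurisubharmonic except at the two ends of the orbit. The last two sections contain the proofs of Theorems \ref{measures} and \ref{example}.

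\section{Inequalities for positive forms}\label{s:forms}

Let $\Pc$ be the set of quasi-psh functions $\phi$ on $X$ with $\ddc\phi\geq-\omega$ and $\max\phi=0$. By Skoda's uniform estimate, the volume of $\{\phi<-\rho\}$ is at most $Ce^{-c\rho}$, with $C,c>0$ independent of $\phi\in\Pc$. Each $\phi\in\Pc$ is a decreasing limit of smooth $\omega$-psh functions. See \cite{GZ} for these facts. In this section, $Y$ is a connected compact K\"ahler manifold of dimension $k$. Positivity of forms always means strong positivity, and is not assumed to be strict.

\begin{theorem}[Popovici \cite{Popovici}]\label{big}
Let $\alpha,\beta$ be smooth positive closed $(1,1)$-forms on $Y$ with $\int\alpha^k>k\int\alpha^{k-1}\wedge\beta$. Then $\alpha-\beta+\ddc u$ dominates a K\"ahler form for some quasi-psh function $u$.
\end{theorem}

Our first lemma is a form of the comparison principle.

\begin{lemma}\label{compare}
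Let $\alpha,\beta$ be smooth positive closed $(1,1)$-forms on $Y$, and let $\Theta$ be a product of $k-q$ such forms. If $U$ is quasi-psh and $\rho\,\ddc U\geq\alpha-\beta$ for some $\rho>0$, then
$$\int e^U\alpha^q\wedge\Theta\leq\int e^U\beta^q\wedge\Theta.$$
\end{lemma}
\begin{proof}
Local regularization gives $\rho\,\ddc e^U\geq e^U(\alpha-\beta)$. Multiply by the positive closed form $\sum_{i<q}\alpha^i\wedge\beta^{q-1-i}\wedge\Theta$ and apply Stokes' formula.
\end{proof}

The second lemma adapts the argument of \cite{Popovici}, which refines that of \cite{Xiao}, to forms that are not closed.

\begin{lemma}\label{split}
Let $\alpha$ be a K\"ahler form on $Y$. Let $S,T$ be positive forms with measurable coefficients, of bidegrees $(k-q,k-q)$ and $(q,q)$, and let $\nu\leq S\wedge T$ be a finite positive measure. There is a smooth function $\phi$ such that $\max\phi=0$, $\widetilde\alpha:=\alpha+\ddc\phi>0$ and, for all $\rho>0$,
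$$\nu(Y)\leq2\nu\{\phi<-\rho\}+\frac{C_0}{\int\alpha^k}\int e^{\phi/\rho}S\wedge\widetilde\alpha^q\int e^{\phi/\rho}T\wedge\widetilde\alpha^{k-q}.$$
The constant $C_0\geq1$ depends only on $k$.
\end{lemma}
\begin{proof}
Scaling $\nu$ and $S$, assume that $\nu(Y)=1$. Choose a smooth volume form $\nu'>0$ of mass 1 with $\|\nu-\nu'\|\leq1/4$. Yau's theorem \cite{Yau} gives $\phi$ such that $\widetilde\alpha^k=(\int\alpha^k)\nu'$. In a unitary frame for $\widetilde\alpha$, the coefficients of a positive form are controlled by its trace. Hence the densities satisfy
$$\nu\cdot\widetilde\alpha^k\leq C(k)\,(S\wedge\widetilde\alpha^q)\cdot(T\wedge\widetilde\alpha^{k-q}).$$
Put $E=\{\phi\geq-\rho\}$. There is nothing to prove if $\nu(E)\leq1/2$. Otherwise $\int_E\sqrt{\nu\nu'}\geq\int_E\min(\nu,\nu')\geq1/4$. We conclude by the Cauchy--Schwarz inequality on $E$, where $e^{\phi/\rho}\geq e^{-1}$.
\end{proof}

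When $S,T$ are smooth and closed, take $\rho$ large and apply Stokes' formula. This gives the known reverse Khovanskii--Teissier inequality
\begin{equation}\label{KT}
\int S\wedge T\int\alpha^k\leq C_0\int S\wedge\alpha^q\int T\wedge\alpha^{k-q}.
\end{equation}
By continuity, it holds for all smooth positive closed $\alpha$.

\section{Orbits and dynamical degrees}\label{s:words}

The graph of $f$ is a finite sum $\sum\Gamma_i$ of irreducible $k$-dimensional analytic subsets of $X^2$, possibly repeated, which project onto both factors. An orbit is a sequence $(x_0,i_1,x_1,i_2,\ldots)$ with $(x_{j-1},x_j)\in\Gamma_{i_j}$ and $x_j$ outside the indeterminacy set. The entropy $h(f)$ equals that of the shift $\sigma$ on the closure $X_\infty$ of the set of infinite orbits \cite[Section 4]{DS}.

Fix a non-empty proper analytic subset $Z\subset X$ such that, over $X\setminus Z$, each $\Gamma_i$ is an unramified covering on which the second projection is locally biholomorphic. Fix a quasi-psh function $v\leq-1$ such that $\ddc v\geq-\omega$ and $|v|$ is comparable to $1+|\log\dist(\cdot,Z)|$, see \cite[Lemma 2.1]{DP}. The \L ojasiewicz inequality gives a constant $C$ with the following property, where $r(x):=e^{Cv(x)}$.

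\medskip\noindent
(\L) {\it For $x\notin Z$, the part of $\Gamma_i$ over the ball $B(x,r(x))$ is a union of graphs of holomorphic maps $g$ with $\|Dg\|,\|(Dg)^{-1}\|\leq1/r(x)$. At each point of the ball, the values of two distinct such maps are at least $r(x)$ apart.}
\medskip

For an interval $J=[s,t]$ with integer ends, let $\Oc_J$ be the manifold of sequences $(x_s,i_{s+1},\ldots,i_t,x_t)$ with $(x_j,x_{j+1})\in\Gamma_{i_{j+1}}$ and $x_j\notin Z$ for $s\leq j<t$. Put
$$|J|=t-s,\qquad\omega_j=x_j^*\omega,\qquad V_J=\sum_{s\leq j<t}v(x_j).$$
We identify intervals which differ by a translation. Note that $\Oc_{[s,t']}$ is the fiber product of $\Oc_{[s,t]}$ and $\Oc_{[t,t']}$ over $X$.

A {\it word} on $J$ is a connected component of $\Oc_J$. There are finitely many words on $J$, and only one if $f$ is a map. A word $c$ determines a word $c|_I$ on each $I\subset J$, and $c\to c|_I$ is dominant and generically finite. We apply Section \ref{s:forms} on {\it models} of words, that is, K\"ahler desingularizations of their closures. These are always chosen to dominate the other models involved. Define
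$$\lambda_q(c)=\int_c\omega_s^{k-q}\wedge\omega_t^q,\qquad\delta_q(c)=\lambda_q(c)/\lambda_0(c).$$
The integer $\lambda_0(c)$ is the degree of $x_s:c\to X$. The sum $\lambda_q(f^n)$ of the $\lambda_q(c)$ over the words on $[0,n]$ defines the dynamical degrees: $\lambda_q(f^n)=d_q^ne^{o(n)}$.

\begin{lemma}\label{mixed}
Let $t_0\leq\cdots\leq t_r$, let $c$ be a word on $[t_0,t_r]$, and put $c_i=c|_{[t_{i-1},t_i]}$. Let $\Theta$ be a product of $k$ forms among $\omega_{t_0},\ldots,\omega_{t_r}$, of which $q_i$ are taken from $\omega_{t_i},\ldots,\omega_{t_r}$. Then
$$\int_c\Theta\leq C_0^r\,\lambda_0(c)\prod_{i=1}^r\delta_{q_i}(c_i).$$
\end{lemma}
\begin{proof}
Write $\Theta=S\wedge\omega_{t_r}^{q_r}$. Inequality \eqref{KT} with $\alpha=\omega_{t_{r-1}}$ gives $\int_c\Theta\leq C_0\,\delta_{q_r}(c_r)\int_cS\wedge\omega_{t_{r-1}}^{q_r}$, because the degree of $c\to c_r$ cancels in the quotient. Repeat this step $r$ times.
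\end{proof}

Summing over all the words $c$ with given restrictions $c_1,\ldots,c_r$, we get
\begin{equation}\label{submult}
\sum_c\lambda_0(c)=\prod_i\lambda_0(c_i),\qquad\sum_c\lambda_q(c)\leq C_0^r\prod_i\lambda_q(c_i).
\end{equation}
In the same way, there is a constant $D>0$ such that, if $|J|\geq1$ and $j_1,\ldots,j_k\in J$,
\begin{equation}\label{total}
\int_{\Oc_J}\omega_{j_1}\wedge\cdots\wedge\omega_{j_k}\leq e^{D|J|}.
\end{equation}
In particular $\delta_q(c)\leq e^{D|J|}$ for every word $c$ on $J$. We also have, for $j\in J$, $\phi\in\Pc$ and $B,\rho>0$,
\begin{equation}\label{tail}
\int_{\{V_J\geq-B,\ \phi(x_j)<-\rho\}}\omega_{j_1}\wedge\cdots\wedge\omega_{j_k}\leq Ce^{CB-c\rho}.
\end{equation}
Indeed, (\L) gives $\omega_i\leq e^{CB}\omega_j$ on this set. If the set is not empty, then $|J|\leq B$, so $x_j$ has degree at most $e^{DB}$. Skoda's estimate now gives \eqref{tail}.

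\section{Entropy and tame orbits}\label{s:entropy}

No hypothesis on the degrees is made in this section. The volume on $\Oc_{[0,n]}$ is the measure $(\omega_0+\cdots+\omega_n)^k$. The growth rate of its total mass is $\lov(f)$. An orbit in $\Oc_{[0,n]}$ is {\it $A$-tame} if $V_{[0,n]}\geq-An$. Put
$$\lov_A(f)=\limsup_{n\to\infty}\frac1n\log{\rm volume}\{V_{[0,n]}\geq-An\}.$$

\begin{theorem}\label{yomdin}
If $\lov_A(f)>-\infty$, there is a $\sigma$-invariant probability measure $\mu$ on $X_\infty$ with $\int v(x_0)\,d\mu\geq-A$ and $h_\mu(\sigma)\geq\lov_A(f)$. In particular, $h(f)\geq\lov_A(f)$.
\end{theorem}

The theorem rests on a local estimate.

\begin{proposition}\label{local}
Given $A,\eta>0$, there is $\epsilon>0$ such that the following holds for $n$ large. For all points $a_0,\ldots,a_{n-1}$ and indices $i_1,\ldots,i_n$, the $A$-tame orbits with these indices and with $\dist(x_j,a_j)\leq\epsilon$ for $j<n$ have volume at most $e^{\eta n}$.
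\end{proposition}
\begin{proof}
Let $M$ be a large integer, $\epsilon=e^{-M^2}$ and $\tau=M^{-1/2}$. The constants $c,C$ do not depend on $M$, on the points or on the indices. Cutting off $\log(|z|^2+\epsilon^2)$ in a chart centered at $a_j$ and normalizing, we obtain a smooth function $g_j\geq0$ on $X$ with
$$\big|g_j-c\log\big(1+\dist(\cdot,a_j)/\epsilon\big)\big|\leq C,\qquad0\leq\omega+\ddc g_j\leq C\epsilon^{-2}\omega.$$
For $J=[s,t]$, put
$$H_J=V_J-\sum_{s\leq j<t}g_j(x_j),\qquad\Omega_J=\sum_{s\leq j\leq t}\omega_j+\sum_{s\leq j<t}x_j^*(\omega+\ddc g_j).$$
Then $H_J\leq V_J$ and $\ddc H_J\geq-\Omega_J$. By \eqref{total} and Stokes' formula, $\Omega_J^k$ has mass at most $e^{C|J|}$. Consider the integral of $e^{\tau H_J}\Omega_J^k$ over the orbits with the prescribed indices. Let $Q_\ell$ be the supremum of 1 and of these integrals, over all points and indices, for $|J|=\ell$. We claim that
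\begin{align}
Q_\ell&\leq M^C&&\text{if }M\leq\ell<2M,\label{Q1}\\
Q_\ell&\leq\ell^CQ_{\ell'}Q_{\ell''}&&\text{if }\ell=\ell'+\ell''\text{ and }\ell',\ell''\geq M.\label{Q2}
\end{align}
Repeated bisection then gives $\log Q_n\leq Cn\sum_{i\geq0}\log(2^iM)/(2^iM)\leq Cn(\log M)/M$ for $n\geq M$. On the set in the statement, $H_{[0,n]}\geq-(A+C)n$. Its volume is thus at most $e^{\tau(A+C)n}Q_n$, which is less than $e^{\eta n}$ for $M$ large.

We prove \eqref{Q1}. Let $E$ be the set of orbits with $V_J\geq-M^{7/4}$ and $\dist(x_j,a_j)\leq\epsilon^{1/2}$ for $s\leq j<t$. Outside $E$ we have $\tau H_J\leq-M^{5/4}$, so this part contributes at most 1. If $E\neq\varnothing$, take an orbit $(b_j)$ in $E$. Then $\prod_{j<t}r(b_j)\geq e^{-CM^{7/4}}$, which is much larger than $\epsilon^{1/12}$. Let $B$ be a coordinate ball of center $b_s$ and radius $\epsilon^{1/3}$. By (\L), the branches through $(b_j)$ define holomorphic maps $F_j:B\to B(b_j,\epsilon^{1/4})$ for $j<t$. There are at most $d_0$ choices for a last map $F_t$, each with image of diameter at most $\epsilon^{1/4}$.

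By the separation of branches in (\L), every orbit in $E$ is of the form $(F_j(x))_j$ with $x\in\frac12B$. The pull-back of $\Omega_J$ to $B$ has a potential bounded by $CM^3$. The Chern--Levine--Nirenberg inequality, which is invariant under dilations, gives $\int_E\Omega_J^k\leq CM^{3k}$. This proves \eqref{Q1}.

To prove \eqref{Q2}, cut $J$ at a time $j$ into intervals $J',J''$ of lengths $\ell',\ell''$. We have $H_J=H_{J'}+H_{J''}$ and $\Omega_J\leq\Omega_{J'}+\Omega_{J''}$. So it suffices to bound the mass of $\nu=S\wedge T$, where
$$S=(x_j)_*\big(e^{\tau H_{J'}}\Omega_{J'}^{k-q}\big),\qquad T=(x_j)_*\big(e^{\tau H_{J''}}\Omega_{J''}^q\big).$$
Apply Lemma \ref{split} on $(X,\omega)$ with $\rho=\ell^3$, and write $\widetilde\omega=\omega+\ddc\phi$. Distinguishing $V_J<-\ell^2$ from $V_J\geq-\ell^2$ and using \eqref{tail}, we get
$$\nu\{\phi<-\ell^3\}\leq e^{C\ell-\tau\ell^2}+(C\ell\epsilon^{-2})^ke^{C\ell^2-c\ell^3}\leq1.$$
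Moreover, $\ell^3\ddc\big(\tau H_{J'}+\phi(x_j)/\ell^3\big)\geq x_j^*\widetilde\omega-2\ell^3\Omega_{J'}$. Lemma \ref{compare} gives $\int e^{\phi/\rho}S\wedge\widetilde\omega^q\leq(2\ell^3)^qQ_{\ell'}$. The analogous bound holds for $T$, and \eqref{Q2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{yomdin}]
Almost every finite orbit extends to an infinite one. Lift the normalized volume of the $A$-tame orbits in $\Oc_{[0,n]}$ to a probability measure $\mu_n$ on $X_\infty$. Let $\mu$ be a limit of $\frac1n\sum_{j<n}\sigma^j_*\mu_n$ along a sequence realizing $\lov_A(f)$. Since $v$ is upper semi-continuous, $\int v(x_0)\,d\mu\geq-A$.

Given $\eta$, take $\epsilon$ as in Proposition \ref{local}. Let $\xi$ be a finite partition of $X_\infty$, with $\mu$-negligible boundaries, whose atoms determine $i_1$ and determine $x_0$ up to $\epsilon$. Along our sequence, each atom of $\bigvee_{j<n}\sigma^{-j}\xi$ has $\mu_n$-measure at most $e^{(\eta-\lov_A(f)+o(1))n}$. Misiurewicz's argument \cite[proof of Theorem 8.6]{Walters} gives $h_\mu(\sigma,\xi)\geq\lov_A(f)-\eta$. The last assertion follows from the variational principle.
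\end{proof}

\section{Volume of tame orbits}\label{s:growth}

In view of \eqref{DS} and Theorem \ref{yomdin}, Theorem \ref{main} is a consequence of the following statement.

\begin{theorem}\label{tame}
If $d_p$ is strictly dominant, then $\lov_A(f)\to\log d_p$ as $A\to\infty$.
\end{theorem}

Choose $\gamma>0$ with $d_q<e^{-2\gamma}d_p$ for $q\neq p$, and an integer $m\geq3$ with $\gamma(m-1)\geq2D$. Let $\eta>0$ be arbitrary, subject to $\kappa:=3m\eta\leq\gamma/12$. Finally, let $N$ be an integer, large in terms of $f$ and these constants. A word $c$ of length $n$ is {\it good} if
\begin{enumerate}
\item[(G1)] $\delta_q(c)\leq e^{-\gamma n}\delta_p(c)$ for every $q\neq p$;
\item[(G2)] $\delta_p(c')\delta_p(c'')\leq e^{\eta n}\delta_p(c)$ whenever $c$ is cut into two words $c',c''$.
\end{enumerate}
Otherwise it is {\it bad}. For a map, all long words are good. In general we have to select words which can be concatenated. We imitate Katok's construction of horseshoes \cite{Katok}.

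\begin{lemma}\label{select}
There are arbitrarily large multiples $L$ of $N$, each with a word $a$ of length $mN$ and a set $\Wc$ of words on $[0,L+mN]$, such that
\begin{enumerate}
\item[i)] every $w\in\Wc$ restricts to $a$ on $[0,mN]$ and on $[L,L+mN]$;
\item[ii)] $w|_J$ is good if $w\in\Wc$, $|J|\geq N$ and $\dist(J,\{0,L\})\leq12m|J|$;
\item[iii)] $\sum_{w\in\Wc}\lambda_p(w)\geq e^{-\eta L}d_p^L\,\lambda_p(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each word the weight $\lambda_p$. By \eqref{submult}, the bad words of length $n\geq N$ have total weight at most
$$e^{\gamma n}\sum_{q\neq p}\lambda_q(f^n)+e^{-\eta n}\sum_{j=0}^n\lambda_p(f^j)\lambda_p(f^{n-j})\leq e^{-\eta n/2}d_p^n.$$

Now let $n\to\infty$, and let $c$ be a word on $[0,n]$. Call a time $s$ {\it exposed} if $\dist(s,J)\leq12m|J|$ for some $J$ such that $|J|\geq N$ and $c|_J$ is bad. Suppose that more than $n/2N$ multiples of $N$ are exposed. Vitali's covering lemma, applied to the enlarged intervals, gives disjoint such intervals $J$ of total length at least $\theta n$, where $\theta=1/(152m)$.

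Put $\epsilon=\theta\eta/8$. Since $N$ is large, there are at most $e^{\epsilon n}$ families of disjoint intervals of length at least $N$ in $[0,n]$. Each family has $r\leq n/N$ members. Use \eqref{submult}, with the bound $\lambda_p(f^j)\leq C_\epsilon e^{\epsilon j}d_p^j$ on the gaps. The words which are bad on all members of a given family of total length at least $\theta n$ have weight at most
$$(C_0^2C_\epsilon)^{r+1}e^{\epsilon n-\theta\eta n/2}d_p^n\leq e^{-2\epsilon n}d_p^n.$$
Hence the words with at most $n/2N$ exposed multiples of $N$ have total weight $d_p^ne^{o(n)}$.

Let $P$ be the number of words of length $mN$. Each of the remaining words has two non-exposed multiples $s<s'\leq n-mN$ of $N$, with $s'-s\geq n/4P$, at which the same word $a$ of length $mN$ begins. Some triple $(s,s',a)$ occurs for a set of words of weight $d_p^ne^{o(n)}$. Put $L=s'-s$, and let $\Wc$ be the set of their restrictions to $[s,s'+mN]$. Then {\it i)} and {\it ii)} hold. By \eqref{submult}, $\Wc$ has weight at least $d_p^Le^{-o(n)}$. This gives {\it iii)}, since $L\geq n/4P$.
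\end{proof}

Fix such $L\geq2mN$, $a$ and $\Wc$. From now on, the constants $c,C$ may depend on them. Write $L/N=\sum_{i=0}^hn_i2^i$ with $2m\leq n_i\leq6m$. For this, take $h$ maximal with $2m(2^{h+1}-1)\leq L/N$ and expand the remainder in base 2. Cut $[0,L]$ into $n_i$ {\it blocks} of length $2^iN$ for each $i$. Place first $m$ blocks of each length, in increasing order, and then the other blocks in decreasing order. Extend this subdivision periodically.

We obtain times $0=t_0<t_1<\cdots$ and blocks $I_n=[t_{n-1},t_n]$. The lengths of $m$ consecutive blocks differ by a factor at most 2. Each block $I$ is at distance at most $12m|I|$ from $L\Z$, and $[0,mN]$ consists of $m$ blocks. Put $y_n=x_{t_n}$ and $\beta_n=\omega_{t_n}$.

Fix a sequence $w_0,w_1,\ldots$ in $\Wc$, and place $w_j$ on $[jL,(j+1)L+mN]$. Our estimates will be uniform in this sequence. Any union $J$ of at most $m$ consecutive blocks lies in one of these intervals. So it carries a well-defined word, which is good by Lemma \ref{select}. We denote the numbers $\delta_q$ of this word by $\delta_q(J)$.

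Let $W_{r,n}$ be the union of the words on $[t_r,t_n]$ which agree with every $w_j$ on the common interval, and put $W_n=W_{0,n}$. Then $W_n\subset W_r\times_XW_{r,n}$. For $n\geq1$, let $j\geq0$ be minimal with $t_n\leq(j+1)L+mN$, and let $E_n$ be the degree of $w_j|_{[jL,t_n]}\to w_j|_{[jL,t_{n-1}]}$. If $t_r\leq jL$, a generic orbit in $W_{r,n-1}$ has exactly $E_n$ extensions in $W_{r,n}$. If $t_r>jL$, then $t_n<t_r+2L$. Therefore
\begin{equation}\label{sheets}
\deg(y_0:W_n\to X)=E_1\cdots E_n,\qquad\deg(y_r:W_{r,n}\to X)\leq d_0^{2L}E_{r+1}\cdots E_n.
\end{equation}
Put $\Lambda_n=E_n\delta_p(I_n)$. Since $\delta_0=1$, (G1) gives $\Lambda_n\geq1$.

We now construct the weight. On the word carried by $I_i\cup I_{i+1}$, let $\alpha=\beta_{i-1}+\beta_{i+1}$. The indices $q$ and $q+1$ cannot both equal $p$. So Lemma \ref{mixed}, (G1) and (G2) give
$$\frac{\int\alpha^{k-1}\wedge\beta_i}{\int\alpha^k}\leq2^kC_0^2\max_q\frac{\delta_{q+1}(I_i)\delta_q(I_{i+1})}{\delta_p(I_i\cup I_{i+1})}\leq2^kC_0^2e^{-(\gamma-3\eta)N}<\frac1{4k}.$$
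Apply Theorem \ref{big} to $\alpha/4$ and $\beta_i$, and add a small multiple of $V_{I_i\cup I_{i+1}}$ to the potential. We obtain a quasi-psh function $u_i$ on a model of this word with
$$\ddc u_i\geq\beta_i-\tfrac14(\beta_{i-1}+\beta_{i+1}),\qquad u_i\leq c\,V_{I_i\cup I_{i+1}}.$$
Only finitely many words occur, and we make one choice for each. For a large parameter $R$, define $U_{r,n}=R^{-1}\sum_{r<i<n}u_i$ and $U_n=U_{0,n}$. Then
\begin{gather}
R\,\ddc U_{r,n}\geq\frac12\sum_{r<i<n}\beta_i-\frac14(\beta_r+\beta_n),\label{psh}\\
R\,U_{r,n}\leq c\,V_{[t_r,t_n]}\quad\text{if }n-r\geq2.\label{poles}
\end{gather}
Consider the weighted mass and the measure on $W_n$ given by
$$M_n=\int_{W_n}e^{U_n}(\beta_0+\beta_n)^k,\qquad\nu_n=e^{U_n}\beta_0^{k-p}\wedge\beta_n^p.$$

\begin{proposition}\label{growth}
If $R$ is large enough, then $M_{n+1}\geq e^{-\kappa|I_{n+1}|}\Lambda_{n+1}M_n$ for all $n\geq0$.
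\end{proposition}

The proof is by induction. If the inequality holds for all indices less than $n$, then
\begin{equation}\label{IH}
\Lambda_{r+1}\cdots\Lambda_nM_r\leq e^{\kappa(t_n-t_r)}M_n\quad\text{for }0\leq r\leq n.
\end{equation}
Note that $M_0\geq1$. The key point is that $\nu_n$ then has little mass near the poles of any quasi-psh function.

\begin{lemma}\label{hole}
For every $\epsilon>0$ there is $R_0$ with the following property. If $R\geq R_0$, $n\geq1$ and \eqref{IH} holds, then $\nu_n\{\phi(y_n)<-\epsilon R\}\leq\epsilon M_n$ for all $\phi\in\Pc$.
\end{lemma}
\begin{proof}
We choose a large integer $K$, and then $R_0$. Put $\ell_0=0$, $\rho_0=\epsilon R$, and $\ell_i=2^iK$, $\rho_i=R\ell_i^3$ for $i\geq1$. When $\ell_i<n$, define
$$h_i=\sup_{\phi\in\Pc}\nu_n\{\phi(y_{n-\ell_i})<-\rho_i\},$$
and put $h_i=0$ otherwise. It suffices to prove that
\begin{equation}\label{chain}
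h_i\leq2h_{i+1}+e^{-\ell_{i+1}}M_n,
\end{equation}
since then $h_0\leq\sum_i2^ie^{-\ell_{i+1}}M_n\leq\epsilon M_n$. Fix $i$ with $\ell_i<n$, and put
$$\ell=\ell_{i+1},\quad s=n-\ell_i,\quad r=\max(n-\ell,0),\quad\rho=\rho_i,\quad\rho'=R\ell^3.$$
By regularization, we only have to consider smooth $\phi\in\Pc$.

We first show that
\begin{equation}\label{small}
\int_{W_{r,n}\cap\{\phi(y_s)<-\rho/2\}}e^{U_{r,n}}(\beta_r+\beta_n)^k\leq e^{-\ell^2/2}.
\end{equation}
Suppose that $i\geq1$. The region $U_{r,n}<-\ell^2$ contributes at most $e^{C\ell-\ell^2}$, by \eqref{total}. On its complement, $V_{[t_r,t_n]}\geq-CR\ell^2$ by \eqref{poles}. By \eqref{tail}, the complement contributes at most $Ce^{CR\ell^2-cR\ell^3}$. So \eqref{small} holds for $K$ large and all $R\geq1$. If $i=0$, then $\ell=2K$ is fixed, and only finitely many measures $(y_s)_*(\beta_r+\beta_n)^k$ occur. They are absolutely continuous, so Skoda's estimate gives \eqref{small} for $R$ large.

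If $r=0$, then $M_n\geq e^{-\kappa L\ell}$ by \eqref{IH}, and \eqref{chain} follows from \eqref{small}. Assume now that $r>0$. Take a smooth convex function $\chi$ with $0\leq\chi'\leq1$, $\chi=0$ on $(-\infty,-1]$ and $\chi(-1/2)\geq1/4$. Put
$$\psi=\exp\big(-\ell^2\chi(\phi(y_s)/\rho)\big),\qquad\theta=y_s^*\big(\omega+\rho\,\ddc\chi(\phi/\rho)\big).$$
The form $\theta$ is positive and cohomologous to $\beta_s$, and $\ddc\log\psi\geq-\ell^2\theta/\rho$. We have $\psi\leq1$, with equality where $\phi(y_s)\leq-\rho$. We also have $\psi\leq e^{-\ell^2/4}$ where $\phi(y_s)\geq-\rho/2$.

Push forward by $y_r$ the form $e^{U_r}\beta_0^{k-p}$ on $W_r$ and the form $\psi e^{U_{r,n}}\beta_n^p$ on $W_{r,n}$. Call the results $S$ and $T$. As $u_r\leq0$, the measure $\nu=(y_r)_*(\psi\nu_n)$ is bounded by $S\wedge T$. Lemma \ref{split} on $(X,\omega)$ gives $\phi'\in\Pc$ such that, with $\widetilde\omega=\omega+\ddc\phi'$,
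\begin{equation}\label{two}
\nu_n\{\phi(y_s)<-\rho\}\leq\nu(X)\leq2h_{i+1}+C_0\int e^{\phi'/\rho'}S\wedge\widetilde\omega^p\int e^{\phi'/\rho'}T\wedge\widetilde\omega^{k-p}.
\end{equation}
By \eqref{psh} and the bound $\rho'/\rho\leq\ell^4$, valid for $K$ large, we have
\begin{align*}
\rho'\ddc\big(U_r+\phi'(y_r)/\rho'\big)&\geq y_r^*\widetilde\omega-\ell^3(\beta_0+\beta_r),\\
\rho'\ddc\big(U_{r,n}+\log\psi+\phi'(y_r)/\rho'\big)&\geq y_r^*\widetilde\omega-\ell^6(\beta_r+\beta_n+\theta).
\end{align*}
By Lemma \ref{compare}, the first integral in \eqref{two} is at most $\ell^{3k}M_r$, and the second is at most
$$\ell^{6k}\int_{W_{r,n}}\psi e^{U_{r,n}}(\beta_r+\beta_n+\theta)^{k-p}\wedge\beta_n^p.$$

Expand the last integral. By \eqref{total} and \eqref{small}, the terms without $\theta$ contribute at most $e^{C\ell-\ell^2/4}$. In the other terms, bound the weight by 1 and replace $\theta$ with $\beta_s$, using Stokes' formula. Each of these terms has at least $p+1$ factors equal to $\beta_s$ or $\beta_n$. Hence, in Lemma \ref{mixed}, we have $q_j>p$ on every block between $t_r$ and $t_s$. By (G1) and \eqref{sheets}, these terms contribute at most
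$$C\,C_0^\ell\,e^{-\gamma(t_s-t_r)}\Lambda_{r+1}\cdots\Lambda_n.$$
The subdivision is periodic and $s-r\geq\ell/2$, so $t_s-t_r\geq(t_n-t_r)/3$ for $K$ large. Using \eqref{IH}, $\kappa\leq\gamma/12$ and $t_n-t_r\geq N\ell$, we bound the last term of \eqref{two} by
$$C\ell^{9k}\big(e^{C\ell-\ell^2/4}+C_0^\ell e^{-\gamma N\ell/4}\big)M_n.$$
We may assume that $C_0e^{-\gamma N/4}\leq e^{-2}$, since $C_0$ depends only on $k$. Thus \eqref{chain} holds for $K$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Let first $n<m$. Then $W_n$ and $W_{n+1}$ are restrictions of $a$. By (G1), $M_n\leq2^k\lambda_p(W_n)$. By (G2), $\lambda_p(W_{n+1})\geq e^{-\eta mN}\Lambda_{n+1}\lambda_p(W_n)$. For $R$ large, $M_{n+1}\geq\lambda_p(W_{n+1})/2$ by monotone convergence. The inequality follows, as $N$ is large.

Let now $n\geq m$, and assume \eqref{IH}. By Lemma \ref{mixed}, (G1) and \eqref{sheets}, the terms $\beta_0^{k-q}\wedge\beta_n^q$ with $q\neq p$ contribute to $M_n$ at most
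$$2^kC_0^ne^{-\gamma t_n}\Lambda_1\cdots\Lambda_n\leq2^kC_0^ne^{(\kappa-\gamma)t_n}M_n\leq M_n/2.$$
So the pull-back $\nu'$ of $\nu_n$ to $W_{n+1}$ has mass at least $2^{-k-1}E_{n+1}M_n$.

Put $J=[t_{n+1-m},t_n]$ and $I=I_{n+1}$. Let $Y$ be a model of the word on $J\cup I$, and let $\omega_Y\geq\beta_{n+1-m}+\beta_{n+1}$ be a K\"ahler form on it. We only need finitely many pairs $(Y,\omega_Y)$. Let $\phi$ be either $u_n$ or a $2\omega_Y$-psh function with maximum 0. We claim that $\phi\geq C\phi'(y_n)-C$ almost everywhere, for some $\phi'\in\Pc$. Indeed, write $(y_n)_*\omega_Y$ as a smooth form plus $\ddc g$, with $g\leq0$ quasi-psh. The function $(y_n)_*\phi$ is the sum of the values of $\phi$ on a fiber, so it is at most each of these values. For a fixed large $C'$, the function $(y_n)_*\phi+C'g$ is bounded in $L^1$ and its $\ddc$ is at least $-C\omega$. Normalizing it gives $\phi'$.

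Fix a small $\epsilon>0$. By the claim and Lemma \ref{hole}, if $R$ is large, all these functions satisfy $\nu'\{\phi<-R\}\leq\epsilon E_{n+1}M_n$. Let $\nu$ be the image on $Y$ of $e^{u_n/R}\nu'$. Then, for all of them,
\begin{equation}\label{keep}
\nu(Y)-2\nu\{\phi<-2R\}\geq2^{-k-4}E_{n+1}M_n.
\end{equation}

We have $\nu=S\wedge\beta_n^p$, where $S$ is the push-forward of $e^{U_{n+1}}\beta_0^{k-p}$ from $W_{n+1}$ to $Y$. Apply Lemma \ref{split} with $\rho=2R$ and $\alpha=\alpha_0+\tau\omega_Y$, where $\alpha_0=\beta_{n+1-m}+\beta_{n+1}$ and $0<\tau<1$. The positive part of \eqref{psh} absorbs $\beta_{n+1-m}$, so
$$2R\,\ddc\big(U_{n+1}+\phi/2R\big)\geq\widetilde\alpha-2(\beta_0+\beta_{n+1})-\tau\omega_Y.$$
Lemma \ref{compare} gives $\int e^{\phi/2R}S\wedge\widetilde\alpha^p\leq2^kM_{n+1}+O(\tau)$. Letting $\tau\to0$ and using \eqref{keep}, we obtain
$$2^{-k-4}E_{n+1}M_n\leq2^kC_0\,M_{n+1}\,\frac{\int_Y\beta_n^p\wedge\alpha_0^{k-p}}{\int_Y\alpha_0^k}.$$
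By Lemma \ref{mixed}, the quotient is at most $2^kC_0^2\max_q\delta_{p+q}(J)\delta_q(I)/\delta_p(J\cup I)$. The choice of $m$ gives $\gamma|J|\geq D|I|$. So by (G1), $\delta_{p+q}(J)\delta_q(I)\leq\delta_p(J)$ for all $q\geq0$. By (G2), the quotient is at most $2^kC_0^2e^{2m\eta|I|}/\delta_p(I)$. The remaining constants depend only on $k$, so they are absorbed by $e^{m\eta|I|}$. This completes the induction.
\end{proof}

\begin{proof}[End of the proof of Theorems \ref{tame} and \ref{main}]
Take $n$ with $t_n=jL+mN$. For $i<j$, the product of the $E_r$ over the blocks in $[iL+mN,(i+1)L+mN]$ equals $\lambda_0(w_i)/\lambda_0(a)$. By Lemma \ref{mixed}, the product of the $\Lambda_r$ over these blocks is at least
$$C_0^{-L/N-1}\lambda_p(w_i)/\lambda_p(a)\geq e^{-\eta L}\lambda_p(w_i)/\lambda_p(a).$$
Distinct sequences $(w_0,\ldots,w_{j-1})$ give disjoint sets $W_n$. Sum over these sequences. Proposition \ref{growth}, Lemma \ref{select} {\it iii)} and \eqref{poles} give
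$$\int_{\Oc_{[0,t_n]}}e^{cV_{[0,t_n]}/R}(\omega_0+\omega_{t_n})^k\geq e^{-\kappa t_n}\big(e^{-2\eta}d_p\big)^{jL}.$$
By \eqref{total}, the orbits which are not $A$-tame contribute at most $2^ke^{(D-cA/R)t_n}$. This is negligible for $A$ large. Hence $\lov_A(f)\geq\log d_p-\kappa-2\eta$, and $\eta$ is arbitrarily small. Finally, $\lov_A(f)\leq\lov(f)=\log d_p$ by \eqref{DS}.
\end{proof}

\section{Measures of maximal entropy}

In this section $f$ is a map and $d_p$ is strictly dominant. A measure $\mu$ given by Theorem \ref{yomdin} has no mass on $\{x_0\in Z\}$. So $x_0$ identifies it with an adapted $f$-invariant measure of the same entropy. Almost all its ergodic components are adapted, and the average of their entropies is the entropy of $\mu$. Theorem \ref{measures} {\it i)} therefore follows from Theorem \ref{tame} and \eqref{DS}.

In Section \ref{s:growth}, $A$ depends on $\eta$, and this is why we do not obtain a maximizing measure in general. To prove Theorem \ref{measures} {\it ii)}, it suffices to remove this dependence. We do so with heights, in the spirit of \cite{JR,MS}.

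\begin{proposition}
Assume that $X$ is projective and that $X$, $f$, $Z$ are defined over a number field. Then $\lov_A(f)=\log d_p$ for some $A$.
\end{proposition}
\begin{proof}
Choose a normal projective model $\mathcal X$ of $X$ over the ring of integers, with an arithmetically ample hermitian line bundle $\overline H$. We use its curvature in place of $\omega$, which only changes constants. On the closure of the graph of $(f,\ldots,f^n)$ in $\mathcal X^{n+1}$, the bundles $\overline H_j=x_j^*\overline H$ are nef. Put
$$\Theta=\omega_0^{k-p}\wedge\omega_n^p,\qquad\lambda=\int\Theta,\qquad b_j=\overline H_j\cdot\overline H_0^{k-p}\cdot\overline H_n^p\geq0.$$
A theorem of Song \cite{Song} states that $(\overline H_0^{k+1-q}\cdot\overline H_n^q)^{1/n}$ tends to $\max(d_{q-1},d_q)$. Here $d_{k+1}=0$, the case $q=k+1$ being the projection formula. Thus $b_0,b_n\leq e^{o(n)}\lambda$.

Let $s\neq0$ be a fixed section of $\sum_jc_jH_j$ on the graph of a fixed number of iterates. After multiplication by an integer, $s$ extends to the model. Pull it back by a time shift $i$, and put $u=\log\|s\|-C\leq0$. The induction formula for arithmetic intersections, and the non-negativity of the heights of effective cycles for nef bundles \cite{BGS}, give
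\begin{equation}\label{height}
0\leq\int|u|\,\Theta\leq\sum_jc_jb_{i+j}+C\lambda,\qquad\ddc u\geq-\sum_jc_j\omega_{i+j}.
\end{equation}
We apply this to three kinds of sections. First, $BH_0-H_1$ and $BH_1-H_0$ have sections for some integer $B\geq2$. So $b_{j\pm1}\leq Bb_j+C\lambda$. Second, $H_0+H_{2N}-4H_N$ is big for $N$ large, by Lemma \ref{mixed} and Theorem \ref{big}, as in Section \ref{s:growth}. So $4b_j\leq b_{j-N}+b_{j+N}+C\lambda$ for $N\leq j\leq n-N$. The discrete maximum principle gives
$$b_j\leq C\lambda+e^{o(n)}\big(2^{-j/N}+2^{-(n-j)/N}\big)\lambda.$$
Third, a section of a power of $H$ vanishing on $Z$ gives $\int|v(x_j)|\,\Theta\leq C(b_j+\lambda)$.

Fix a small $\epsilon>0$, and put $j=\lceil\epsilon n\rceil$, $J=[j,n-j]$ and $\Omega_J=\sum_{i\in J}\omega_i$. For $n$ large, $\int|V_J|\,\Theta\leq A_0n\lambda/4$, with $A_0$ independent of $\epsilon$. Add up the potentials of the first kind on the first and on the last $j$ steps, with coefficients $1,B,\ldots,B^{j-1}$ starting from each end. By \eqref{height}, we get $g\leq0$ with
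$$\ddc g\geq\omega_0+\omega_n-B^j(\omega_j+\omega_{n-j}),\qquad\int|g|\,\Theta\leq B^je^{o(n)}\lambda.$$
Put $\rho=B^{2j}$. The set $\{g\geq-\rho,\ V_J\geq-A_0n\}$ has $\Theta$-measure at least $\lambda/2$. For $0<\tau<1$, we have $\rho\,\ddc(\tau V_J+g/\rho)\geq\omega_0+\omega_n-2\rho\,\Omega_J$. The map $\Oc_{[0,n]}\to\Oc_J$ has degree $d_k^j$, so Lemma \ref{compare} gives
$$\tfrac12e^{-\tau A_0n-1}\lambda\leq(2\rho)^kd_k^j\int_{\Oc_J}e^{\tau V_J}\Omega_J^k.$$
Let $n\to\infty$ and then $\epsilon\to0$. We find that $\int e^{\tau V_{[0,n]}}\Omega_{[0,n]}^k$ has upper growth rate at least $\log d_p-\tau A_0$. Put $A=A_0+1$. By \eqref{DS}, the part of this integral due to orbits which are not $A$-tame has growth rate at most $\log d_p-\tau A$. Hence $\lov_A(f)\geq\log d_p-\tau A_0$ for every $\tau$.
\end{proof}

\section{An example without a strictly dominant degree}

We prove Theorem \ref{example}. The example is suggested by the non-Archimedean maps of Favre and Rivera-Letelier \cite{FRL} whose entropy is smaller than the logarithm of the degree. The preimages of $(t+1,z')$ are given by
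\begin{equation}\label{quartic}
z^4-z'z^2+t^{-1}=0,
\end{equation}
so $d_2=4$. Let $X$ be a smooth projective model. If $X'\to X$ is a birational morphism, the shift on $X_\infty$ is a factor of the shift on $X'_\infty$. We may therefore assume that $t:X\to\P^1$ is holomorphic.

Every invariant measure on $X_\infty$ is supported on $\{t=\infty\}$. Let $F_n\subset X^{n+1}$ be the fiber over $t=\infty$ of the graph of $(f,\ldots,f^n)$, with its {\it reduced} structure. It is a curve. By Lelong's theorem, as in \cite[Section 4]{DS}, an $\epsilon$-separated subset of $F_n$ has at most $C_\epsilon\,{\rm area}(F_n)$ points, with $C_\epsilon$ independent of $n$. By the variational principle, it suffices to prove that
\begin{equation}\label{area}
\int_{F_n}\omega_j\leq C(j+1)2^j\quad\text{for }0\leq j\leq n.
\end{equation}

Let $E$ be a component of the fiber $\{t=\infty\}$ of $X$, with multiplicity $b$. It defines a valuation $\val$ on the subfield $(f^j)^*\C(X)$ of $\C(X)$, which we normalize by $\val(1/t)=1$. Its value group is $b^{-1}\Z$. For an extension $w$ of $\val$ to $\C(X)$, let $e(w)$ be the ramification index and $r(w)$ the residue degree. Distinct components of $F_n$ which are sent onto $E$ by $x_j$ give distinct extensions $w$. The degree of such a component over $E$ is at most the corresponding $r(w)$. So we have to bound $\sum_wr(w)$.

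Extend $\val$ to an algebraic closure of the subfield. The $4^j$ embeddings of $\C(X)$ in this closure are obtained by solving \eqref{quartic} $j$ times, with translates of $t$ in place of $t$. Each $w$ is induced by $e(w)r(w)$ embeddings. If $x=w(z)$ has denominator ${\rm den}(x)$, then $e(w)\geq{\rm den}(x)/b$. Denote by $N_j(x)$ the number of embeddings for which $z$ has valuation $x$. Then
$$\sum_wr(w)\leq b\sum_x\frac{N_j(x)}{{\rm den}(x)}.$$

Put $y=\val(z')$ in \eqref{quartic}, and consider the Newton polygon. If $y<1/2$, two roots have valuation $y/2<1/4$ and two have valuation $(1-y)/2>1/4$. If $y\geq1/2$, the four roots have valuation $1/4$. Hence, after $j$ steps, at most $2^j$ solutions have $x\leq0$, and at most $2^j$ have $x\geq1/2$. It follows that $N_{j+1}(1/4)\leq2^{j+2}$. For $x\neq1/4$, we have $N_{j+1}(x)=2N_j(y)$ with $y=\min(2x,1-2x)$. By induction, $N_j(x)\leq2^{j+1}$ for all $x$.

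The values $x$ which occur lie in a fixed bounded interval, and their denominators divide $2^{j+2}b$. This integer has $O(j+1)$ divisors, and $O(q)$ of the values have denominator $q$. Therefore $\sum_wr(w)\leq C(j+1)2^j$. This proves \eqref{area} and Theorem \ref{example}. \hfill$\square$

\end{document}
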